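# The exact range of cancellation in short Kloosterman sums, and the error term for Euler's function

Claude

*Autonomous unpublished manuscript*

**Abstract.** For prime $q$, we prove that $\sum_{n\le N}e(a\bar n/q)=o(N)$ uniformly in $a\not\equiv0$ if and only if $\log N/\log\log q\to\infty$. Cancellation was previously known only for $\log N$ larger than about $(\log q)^{2/3}$. Our upper bound holds for every modulus, with bounded multiplicative coefficients, and also for the phase $x/n$. It follows that the error terms for $\sum_{n\le x}\varphi(n)$ and $\sum_{n\le x}\sigma(n)$ are $O(x(\log\log x)^2\log\log\log x)$. This removes the factor $(\log x)^{2/3}$ from the bounds of Walfisz and Liu.

## 1. Introduction

Write $e(t)=e^{2\pi it}$ and $\psi(t)=\{t\}-\frac12$, and let $\bar n$ be the inverse of $n$ modulo $q$. How short can the sums
$$\sum_{n\le N,\ (n,q)=1}e(a\bar n/q)\qquad\text{and}\qquad\sum_{n\le N}e(x/n)$$
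be and still exhibit cancellation?

### Previous results

**Kloosterman sums.** Weil's bound treats $N\ge q^{1/2+\varepsilon}$. Karatsuba [Ka] introduced a method for much shorter sums, which was developed by Bourgain and Garaev [BoG1, BoG2] and by Korolev [Ko1]. For prime $q$ and $N\le\sqrt q$, the widest known range comes from the bound
$$O\Big(N\frac{\log 2\Delta}{\Delta}\Big),\qquad \Delta=\frac{\log N}{(\log q)^{2/3}(\log\log q)^{1/3}}>1,$$
which allows bounded multiplicative coefficients (see [Ko2, §3]). Even for powerful moduli, the known range is $\log N\gg(\log q)^{2/3}$ [Ko3].

**The phase $x/n$.** Vinogradov's method saves a factor $\exp(-c(\log N)^3/(\log x)^2)$ for $N\le\sqrt x$ (see [Wa], [Su]). It meets the same barrier $2/3$.

**Mean values.** Put
$$E_\varphi(x)=\sum_{n\le x}\varphi(n)-\frac{3x^2}{\pi^2},\qquad E_\sigma(x)=\sum_{n\le x}\sigma(n)-\frac{\pi^2x^2}{12}.$$
In 1963 Walfisz [Wa] proved $E_\sigma(x)\ll x(\log x)^{2/3}$ and $E_\varphi(x)\ll x(\log x)^{2/3}(\log\log x)^{4/3}$. Liu [Li] replaced $4/3$ by $1/3$, and Suzuki [Su] generalised this. Montgomery [Mo] proved $E_\varphi(x)=\Omega_\pm(x\sqrt{\log\log x})$ and conjectured $E_\varphi(x)\ll x\log\log x$.

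### New results

We treat two cases together.

* **Modular case.** Let $q\ge100$ be any integer, $(a,q)=1$ and $2\le N\le q$. Put $\theta(n)=a\bar n/q$, $X=q$ and $Y=N$.
* **Real case.** Let $x\ge100$ and $2\le N\le x/2$. Put $\theta(n)=x/n$, $X=x$, $Y=\min(N,x/N)$ and $q=1$.

In both cases set
$$L=\log\log X,\qquad u=\frac{\log Y}{L}.$$

**Theorem 1.** *Let $f$ be multiplicative with $|f|\le1$, and let $\beta\in\mathbb R$. With absolute implied constants,*
$$\sum_{n\le N,\ (n,q)=1}f(n)e(\theta(n))\ll N\min\Big(u^{-1/5},\frac{\log L}{u}\Big),\tag{1}$$
$$\sum_{n\le N,\ (n,q)=1}f(n)\psi(\theta(n)-\beta)\ll N\,\frac{\log L}{u}.\tag{2}$$

The range in which (1) gives cancellation for short sums is best possible.

**Theorem 2.** *Let $q\to\infty$ through primes, and let $N=N(q)<q$ be a positive integer. Then*
$$\max_{(a,q)=1}\Big|\sum_{n\le N}e(a\bar n/q)\Big|=o(N)\quad\Longleftrightarrow\quad\frac{\log N}{\log\log q}\to\infty.$$
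*Likewise, for positive integers $N=N(X)\le\sqrt X$, we have $\sup_{X\le x\le2X}|\sum_{n\le N}e(x/n)|=o(N)$ if and only if $\log N/\log\log X\to\infty$.*

Granville and Soundararajan [GS] found the same threshold for character sums, assuming GRH.

**Theorem 3.** *For $x\ge100$,*
$$E_\varphi(x),\ E_\sigma(x)\ll x(\log\log x)^2\log\log\log x.$$

Thus the maximal order of $|E_\varphi(x)|/x$ lies between two fixed powers of $\log\log x$. We do not prove Montgomery's conjecture itself.

For prime $q$, let $\hat s_q(a)=q^{-1}\sum_{b\bmod q}s(b,q)e(ab/q)$ be the Fourier transform of the Dedekind sum. Lemke Oliver and Soundararajan [LS] proved
$$\big(\tfrac14e^\gamma-o(1)\big)\log\log q\le\max_{(a,q)=1}\pi|\hat s_q(a)|\ll(\log q)^{2/3}(\log\log q)^2.$$
They predicted the constant $\frac12e^\gamma$, stating the prediction for a parallel quantity $C(k)$.

**Theorem 4.** *As $q\to\infty$ through primes,*
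$$\big(\tfrac12e^\gamma-o(1)\big)\log\log q\le\max_{(a,q)=1}\pi|\hat s_q(a)|\ll(\log\log q)^2\log\log\log q.$$

### The method

Our argument loosely resembles the strategy that Bober and Goldmakher [BG] introduced for the least nonresidue. They twist by an auxiliary modulus, so that a very short sum is dominated by a trigonometric polynomial whose size is a question about long sums. They then use smooth numbers to measure how large the short sum is forced to be.

Our twist rests on the identity
$$d\,\theta(dn)\equiv\theta(n)\pmod1.\tag{3}$$
For a $1$-periodic function $g$ and an auxiliary modulus $D$, it gives
$$\sum_{m\mid D}c_m\,g(\theta(m\nu))=G(\theta(D\nu)),\qquad G(t)=\sum_{m\mid D}c_m\,g(Dt/m).$$
In [BG] the polynomial is bounded by its maximum. Here the maximum gives no saving. The main new point, Lemma 5, is that for almost all $\nu$ the maximum can be replaced by an $L^{2r}$ norm with $r\asymp\log\log X$. This norm is a complete average, and the Chinese remainder theorem lets us estimate it.

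The collision count in Lemma 5 is in the spirit of Gallagher's larger sieve [Ga]. Using a high moment to absorb a loss of density is familiar from Chang's lemma [Ch]. Our lower bounds make the smooth-number heuristic of [BG, §3] rigorous for these phases.

## 2. From short sums to complete averages

In §§2–5 we assume that $X$ and $u$ exceed large absolute constants, since otherwise Theorem 1 is trivial. In particular $Y$ exceeds every fixed power of $\log X$ that we need. All arguments of $\theta$ are understood to be coprime to $q$. Put
$$r=\lceil10L\rceil.$$
For a periodic function, $\|\cdot\|_{2r}$ is the $L^{2r}$ norm for the uniform probability measure on a period. For a trigonometric polynomial $G$ on $\mathbb R/\mathbb Z$, put $\|G\|_*=\sum_h|\hat G(h)|$. For real $t$, $\|t\|$ is the distance to the nearest integer.

**Lemma 5.** *Let $D\le Y^{1/20}$ be a positive integer coprime to $q$, and let $G$ have degree at most $Y^{1/16}$. Let $2\le P\le\sqrt N$ and $N^{3/4}\le T\le2N$. Consider the integers $\nu\le T$ that are coprime to $q$ and have a prime factor in $(P,2P]$. All but $O(T(\log X)^{-9})$ of them satisfy*
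$$G(\theta(D\nu))\ll\|G\|_{2r}+\big(P^{-1/(2r)}+(\log X)^{-2}\big)\|G\|_*.$$

*Proof.* We may assume $G\neq0$. Put
$$K=T/P,\quad Q=\lfloor Y^{1/8}\rfloor,\quad R=\min(P,Q),\quad\lambda=\|G\|_{2r}+P^{-1/(2r)}\|G\|_*.$$
Then $Q^2\le K\le N$. Write $\nu=pk$ with $p\in(P,2P]$ prime and $k\le K$. It suffices to bound the number of exceptional pairs $(p,k)$.

*Step 1: collisions are rare.* In the modular case, call $(k,k')$ *close* if $k=k'$. In the real case, call it close if
$$\xi=\frac xD\Big(\frac1k-\frac1{k'}\Big)$$
satisfies $|\xi|\le2P/R$. This forces $|k-k'|\le2DKT/x\le4DK/Y$. In both cases the number of close pairs is at most $K(1+8DK/Y)\ll K^2/Q^2$.

We claim that if $(k,k')$ is not close, then
$$\#\{p\in(P,2P]:\|\theta(Dpk)-\theta(Dpk')\|\le1/R\}\ll(P/R)\log X.\tag{4}$$

In the modular case, write the difference as $h/q$ modulo $1$, with $|h|\le q/R$. By (3),
$$ph\equiv a\bar D(\bar k-\bar k')\pmod q.$$
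This residue class is nonzero and independent of $p$. Since $|ph|\le2Pq/R$, the integer $ph$ belongs to a fixed set of $O(P/R)$ nonzero integers.

In the real case the difference is $\xi/p$, so $|\xi-ph|\le2P/R$ for some integer $h$. Again $ph$ belongs to a fixed set of $O(P/R)$ integers. They are nonzero because $|\xi|>2P/R$.

In both cases these integers have size $X^{O(1)}$, so each has $O(\log X)$ prime factors. This proves (4).

*Step 2: rounding.* We divide the integers $k$ into at most $Q$ cells. For each cell and each $p$ we choose a grid $\Gamma_p\subset\mathbb R/\mathbb Z$.

* If $P\ge Q$, use a single cell and take $\Gamma_p=\{h/Q:0\le h<Q\}$.
* If $P<Q$, use the cells $\{k:\theta(Dk)\in[c/Q,(c+1)/Q)\bmod 1\}$ for $0\le c<Q$. For the cell indexed by $c$, take $\Gamma_p=\{(c/Q+h)/p:0\le h<p\}$.

In either case there is $z_p(k)\in\Gamma_p$ with
$$\theta(Dpk)-z_p(k)\in[0,1/Q)\pmod 1.$$
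In the second case this follows from $p\,\theta(Dpk)\equiv\theta(Dk)$. Replacing $\theta(Dpk)$ by $z_p(k)$ changes $G$ by
$$O(Y^{1/16}Q^{-1}\|G\|_*)=O((\log X)^{-2}\|G\|_*).$$
It therefore suffices to count the pairs with $|G(z_p(k))|>3\lambda$.

*Step 3: moments on the grids.* For each cell,
$$\sum_p\sum_{z\in\Gamma_p}|G(z)|^{2r}\ll PR\,\lambda^{2r}\log X.\tag{5}$$
To see this, put $\Phi=|G|^{2r}$. Its degree is at most $2rY^{1/16}<Q$, and $\|\Phi\|_*\le\|G\|_*^{2r}$.

If $P\ge Q$, the inner sum in (5) equals $Q\|G\|_{2r}^{2r}$. If $P<Q$, it is at most $p\sum_{p\mid h}|\hat\Phi(h)|$. Each nonzero frequency $h$ has $O(\log X)$ prime factors. The double sum is then
$$\ll P^2\|G\|_{2r}^{2r}+P\|G\|_*^{2r}\log X,$$
which gives (5).

*Step 4: Cauchy–Schwarz.* Fix a cell $\mathcal K$, containing $c(\mathcal K)$ close pairs. Let $n(p,z)$ count the $k\in\mathcal K$ with $z_p(k)=z$. If $z_p(k)=z_p(k')$, then $p$ satisfies the condition in (4). Hence
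$$\sum_{p,z}n(p,z)^2\ll|\mathcal K|^2(P/R)\log X+P\,c(\mathcal K).$$
By (5), only $O(9^{-r}PR\log X)$ pairs $(p,z)$ have $|G(z)|>3\lambda$. By Cauchy–Schwarz, the cell therefore contributes
$$\ll3^{-r}P(\log X)\big(|\mathcal K|+\sqrt{Q\,c(\mathcal K)}\big)$$
exceptional pairs $(p,k)$.

There are at most $Q$ cells, so Step 1 gives
$$\sum_{\mathcal K}\sqrt{Q\,c(\mathcal K)}\le Q\Big(\sum_{\mathcal K}c(\mathcal K)\Big)^{1/2}\ll K.$$
The total is $O(3^{-r}T\log X)=O(T(\log X)^{-9})$. ∎

## 3. Estimating the complete averages

Call a trigonometric polynomial $g$ *admissible* if it has mean zero, has degree at most $(\log X)^3$, and satisfies $\int_0^1|g'|\le1$. Then $|g|\le1$.

Fix an admissible $g$. For a finite set $\mathcal C$ of positive integers, put
$$\kappa(\mathcal C)=\sup_{|c_m|\le1}\Big\|\sum_{m\in\mathcal C}c_m\,g(t/m)\Big\|_{2r}\le|\mathcal C|.$$

**Lemma 6.** *Let $S_1,\dots,S_s$ be disjoint nonempty finite sets of primes, each with reciprocal sum at most $1$. Let $b\ge1$ be an integer and $\mathcal C=\{b\ell_1\cdots\ell_s:\ell_i\in S_i\}$.*

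*(i) We have $\kappa(\mathcal C)\le\prod_{i=1}^s4\sqrt{r|S_i|}$.*

*(ii) Suppose that $g(t)=e(t)/2\pi$, $s\ge2$, $\max S_1<\min S_2$ and $|S_1|,|S_2|\ge K\ge2$. Then*
$$\kappa(\mathcal C)\ll|\mathcal C|\Big(K^{-1/4}+\frac r{K\log K}\Big).$$

*Proof.* By rescaling $t$, assume $b=1$.

(i) We prove the bound for every sum $\sum_{m\in\mathcal C}g_m(t/m)$ with admissible $g_m$, by induction on $s$. The case $s=0$ is clear. Let $\Pi$ be the bound for $S_2,\dots,S_s$, and let $D'$ be the product of all primes in those sets.

Write $t=t'+D'h$, where $t'$ is uniform in $[0,D')$ and $h$ is an independent uniform residue modulo $\prod_{\ell\in S_1}\ell$. The sum is $\sum_{\ell\in S_1}U_\ell$, where
$$U_\ell=\sum_{m\in S_2\cdots S_s}g_{\ell m}\Big(\frac{t'}{\ell m}+\frac{(D'/m)h}{\ell}\Big).$$
The induction hypothesis, applied in the variable $t/\ell$, gives $\|U_\ell\|_{2r}\le\Pi$.

Given $t'$, the variable $U_\ell$ depends only on $h\bmod\ell$. So the $U_\ell$ are conditionally independent. As $\ell\nmid D'$,
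$$\mathbb E(U_\ell\mid t')=\sum_m\tilde g_{\ell,m}(t'/m),\qquad\tilde g_{\ell,m}(z)=\frac1\ell\sum_{j\bmod\ell}g_{\ell m}\Big(\frac{z+j}\ell\Big).$$
Differentiating shows that $\int_0^1|\tilde g_{\ell,m}'|\le1/\ell$, and $\ell\tilde g_{\ell,m}$ is admissible. By induction, the sum of the conditional means has norm at most $\Pi\sum_\ell1/\ell\le\Pi$.

Apply symmetrisation and Khintchine's inequality conditionally on $t'$, and then Minkowski's inequality. This gives
$$\Big\|\sum_\ell\big(U_\ell-\mathbb E(U_\ell\mid t')\big)\Big\|_{2r}\le2\sqrt{2r}\,\Big\|\Big(\sum_\ell|U_\ell|^2\Big)^{1/2}\Big\|_{2r}\le2\sqrt{2r|S_1|}\;\Pi.$$
Since $1+2\sqrt2<4$, the induction is complete.

(ii) By the triangle inequality and rescaling, assume $s=2$. Put $D'=\prod_{\ell'\in S_1}\ell'$ and write $t=t'+D'h$ as before, now with $h$ uniform modulo $\prod_{\ell\in S_2}\ell$. For $\ell\in S_2$ put
$$U_\ell=\frac1{|S_1|}\sum_{\ell'\in S_1}c_{\ell\ell'}\,e\Big(\frac{t'}{\ell\ell'}+\frac{(D'/\ell')h}\ell\Big).$$
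Condition on $t'$. The $U_\ell$ are independent and bounded by $1$. The residues $D'/\ell'$ are distinct modulo $\ell$, because the primes $\ell'$ are distinct and smaller than $\ell$. Parseval's identity gives $\mathbb E|U_\ell|^2\le1/K$.

With $\tau=\frac14\log K$, convexity gives
$$\mathbb E\,e^{\tau|U_\ell|}\le1+e^\tau K^{-1/2}\le\exp(K^{-1/4}).$$
By independence and Markov's inequality, for $w\ge0$,
$$\mathbb P\Big(\frac1{|S_2|}\sum_\ell|U_\ell|>\frac{K^{-1/4}+w/K}\tau\Big)\le e^{-w}.$$
This holds for every $t'$. An exponential random variable of mean $1$ has $L^{2r}$ norm at most $2r$, so (ii) follows. ∎

## 4. Decomposing the sum

We now group the small prime factors of $n$ so that each group has a small common multiple $D$.

Let $I_j$ be the set of primes in $(2^j,2^{j+1}]$ not dividing $q$, so that $|I_j|\ll2^j/(j+1)$. Let $j_0$ be the least integer with $2^{j_0}\ge r^3$, and define $B$ by $2^B=Y^{1/60}$. Thus
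$$j_0\asymp\log L,\qquad B\asymp uL.$$
Let $Z$ be an integer with $j_0<Z\le B$. Let $\mathcal M$ be the set of positive integers all of whose prime factors lie in $\bigcup_{j_0\le j<Z}I_j$.

For $m\in\mathcal M$, call $j$ *simple* if $m$ has exactly one prime factor in $I_j$, counted with multiplicity. Let $s=s(m)$ be the number of simple indices. Write
$$m=b\,\ell_1\cdots\ell_s,$$
where $\ell_1<\dots<\ell_s$ are the corresponding primes. In each $I_j$, the integer $b$ has either no prime factor or at least two. Summing over all possible $b$,
$$\sum_b\frac1b\le\prod_{j\ge j_0}\big(1+O(j^{-2})\big)\ll1.\tag{6}$$

For each $j$ and each $s\ge1$, cut $I_j$, in increasing order, into *blocks* of
$$K_{j,s}=\Big\lceil\frac B{s(j+1)}\Big\rceil$$
consecutive primes. The last block may be shorter. The *class* of $m$ is $\mathcal C=bS_1\cdots S_s$, where $S_i$ is the block containing $\ell_i$ for the parameter $s=s(m)$. All members of $\mathcal C$ have the same $b$, simple indices and blocks. Hence the classes partition $\mathcal M$.

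Write $M_{\mathcal C}=\min\mathcal C$. With products taken over the simple indices,
$$\operatorname{lcm}\mathcal C\le b\prod_j2^{(j+1)K_{j,s}}\le2^B\,b\prod_j2^{j+1}\le2^BM_{\mathcal C}^2.\tag{7}$$
Also $\max\mathcal C\le2^sM_{\mathcal C}$, so
$$\frac{|\mathcal C|}{M_{\mathcal C}}\le\sum_{m\in\mathcal C}\frac{2^{s(m)}}m.\tag{8}$$
Define
$$\Sigma=\sum_{\mathcal C}\frac{\kappa(\mathcal C)}{M_{\mathcal C}}.$$

**Proposition 7.** *Let $g$ be admissible with $\|g\|_*\le\Lambda$, where $1\le\Lambda\le\log X$. For multiplicative $f$ with $|f|\le1$,*
$$\frac1N\sum_{\substack{n\le N\\(n,q)=1}}f(n)g(\theta(n))\ll\Big(\frac{j_0}Z+\frac{j_0\log(2+Z/r)}{\log N}\Big)\Sigma+\frac{r\log2\Lambda}{\log N}+Z\,2^{-B/Z}.$$

*Proof.* We use the standard upper bound sieve [HR]: for $T\ge2$ and any set $\mathcal P$ of primes at most $T^2$, the number of $k\le T$ with no prime factor in $\mathcal P$ is $O(T\prod_{p\in\mathcal P}(1-1/p))$.

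*Choosing a prime factor.* Let $i(n)$ be the largest $i\ge0$ such that $2^{i+1}\le\sqrt N$ and $n$ has a prime factor in $I_i$. Put $i(n)=-1$ if there is none. For $i\ge0$, write $n=pk$ with $p\in I_i$ and sieve $k$. For $i=-1$, sieve $n$. This gives, for every $i$,
$$\#\{n\le2N:(n,q)=1,\ i(n)=i\}\ll N/\log N.\tag{9}$$

Let $i_1$ be the least integer with $2^{i_1}\ge(2\Lambda)^{2r}$. Then $i_1\ge2r>j_0$. By (9), the integers with $i(n)<i_1$ contribute $O(Nr\log(2\Lambda)/\log N)$.

*Factorisation.* Let $i\ge i_1$ and $Z_i=\min(i,Z)$. Let $\mathcal M_i$ consist of the $m\in\mathcal M$ whose prime factors are at most $2^{Z_i}$. It is a union of classes. Let $\mathcal N_i$ consist of the $\nu$ coprime to $q$ that have $i(\nu)=i$ and no prime factor in $(2^{j_0},2^{Z_i}]$.

The integers $n$ coprime to $q$ with $i(n)=i$ are exactly the products $m\nu$ with $m\in\mathcal M_i$ and $\nu\in\mathcal N_i$. The factorisation is unique, and $f(n)=f(m)f(\nu)$. For $T\ge N^{3/4}$ the sieve gives
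$$\#\{\nu\in\mathcal N_i:\nu\le T\}\ll\sum_{p\in I_i}\frac Tp\cdot\frac{j_0}{Z_i}\cdot\frac i{\log N}\ll\frac{Tj_0}{Z_i\log N}.\tag{10}$$

*Large classes.* Discard the classes with $M_{\mathcal C}>2^B$. Over all $i$ together, the number of integers $n\le N$ lost is at most
$$N\sum_{m\in\mathcal M,\ m>2^B}\frac1m\le N2^{-B/Z}\sum_{m\in\mathcal M}m^{-1+1/Z}\ll NZ\,2^{-B/Z}.$$
By (7), each remaining class has $D:=\operatorname{lcm}\mathcal C\le2^{3B}=Y^{1/20}$.

*Separating the variables.* Let $\eta=1/\log X$, and let $\nu^*$ be the largest integer power of $1+\eta$ not exceeding $\nu$. Replace the condition $m\nu\le N$ by $m\nu^*\le N$. This adds only integers in $(N,(1+\eta)N]$, at a total cost of $O(N/\log X)$.

Fix $i$ and a remaining class $\mathcal C\subset\mathcal M_i$. For each power $w$ of $1+\eta$ in $[1,2N]$, put
$$G_w(t)=\sum_{m\in\mathcal C,\ mw\le N}f(m)\,g(Dt/m).$$
By (3), the contribution of $(i,\mathcal C)$ is
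$$\sum_{\nu\in\mathcal N_i,\ \nu\le2N/M_{\mathcal C}}f(\nu)\,G_{\nu^*}(\theta(D\nu)).$$
The degree of $G_w$ is at most $D(\log X)^3\le Y^{1/16}$, and
$$\|G_w\|_{2r}\le\kappa(\mathcal C),\qquad\|G_w\|_*\le\Lambda\,\#\{m\in\mathcal C:mw\le N\}.$$

Apply Lemma 5 with $P=2^i$ and $T=2N/M_{\mathcal C}$ to each of the $O((\log X)^2)$ polynomials $G_w$. There are three contributions.

First, the exceptional $\nu$ contribute $O(N(\log X)^{-7}|\mathcal C|/M_{\mathcal C})$. By (8), $\sum_{\mathcal C}|\mathcal C|/M_{\mathcal C}\ll Z^2\ll(\log X)^2$. There are $O(\log X)$ values of $i$. The total is $O(N(\log X)^{-4})$.

Second, by (10), the terms $\|G_w\|_{2r}$ contribute
$$\ll N\Sigma\sum_{2r\le i\ll\log N}\frac{j_0}{Z_i\log N}\ll N\Sigma\Big(\frac{j_0}Z+\frac{j_0\log(2+Z/r)}{\log N}\Big).$$

Third, consider the terms involving $\|G_w\|_*$. Recombine $m\nu=n\le2N$ and use (9). They contribute
$$\ll\Lambda\sum_{\substack{n\le2N,\ (n,q)=1\\ i(n)\ge i_1}}\Big(2^{-i(n)/(2r)}+\frac1{(\log X)^2}\Big)\ll\frac{N\Lambda r\,2^{-i_1/(2r)}}{\log N}+\frac N{\log X}\ll\frac{Nr}{\log N}.$$
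Together these bounds prove the proposition. ∎

## 5. Proof of Theorem 1

### The bound $N(\log L)/u$

We first show that every admissible $g$ with $\|g\|_*\ll L$ satisfies
$$\sum_{n\le N,\ (n,q)=1}f(n)g(\theta(n))\ll N\frac{\log L}u.\tag{11}$$
We may assume that $u/\log L$ exceeds a large constant. Take $Z=\lfloor B/r\rfloor\asymp u$, so that $Z>j_0$.

For given $j$ and $s\ge1$, summing over the blocks $S$ of $I_j$ gives
$$w_{j,s}:=2^{-j}\sum_S4\sqrt{r|S|}\le4\sqrt r\,2^{-j}\Big(\frac{|I_j|}{\sqrt{K_{j,s}}}+2^{j/2}\Big)\ll\sqrt{\frac{rs}{jB}}+\sqrt r\,2^{-j/2}.$$
Since $rZ\le B$ and $2^{j_0}\ge r$, we get $\sum_{j_0\le j<Z}w_{j,s}\le C\sqrt s$ for an absolute constant $C$. Now $M_{\mathcal C}\ge b\prod_j2^j$, with the product over the simple indices. So Lemma 6(i) and (6) give
$$\Sigma\ll1+\sum_{s\ge1}\frac1{s!}\Big(\sum_jw_{j,s}\Big)^s\le1+\sum_{s\ge1}\frac{(C\sqrt s)^s}{s!}\ll1.$$
Also $\log(2+Z/r)\ll L$, $\log N\ge uL$, and $Z2^{-B/Z}\le B2^{-r}\ll1/\log X$. Proposition 7 therefore gives (11).

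Taking $g(t)=e(t)/2\pi$ proves the second bound in (1).

For (2), let $F_H(t)=\sum_{|h|<H}(1-|h|/H)e(ht)$ be the Fejér kernel, and put $J=\lceil\log X\rceil$. The standard pointwise estimate for the Fejér means of $\psi$ gives
$$|\psi(t)-(\psi*F_{J^2})(t)|\ll\min\Big(1,\frac1{J^2\|t\|}\Big)\ll\frac{1+F_J(t)}J=\frac2J+\frac{F_J(t)-1}J.$$
Both $\psi*F_{J^2}$ and $(F_J-1)/J$ have mean zero, degree at most $J^2$, and $\|\cdot\|_*\ll L$. Both have total variation $O(1)$; for the second this is Bernstein's inequality in $L^1$. They and their translates are therefore bounded multiples of admissible polynomials.

Apply (11) to the first with coefficients $f$, and to the second with coefficients $1$. Since $N/J\ll N/u$, this proves (2).

### The bound $Nu^{-1/5}$

If $u>(\log L)^2$, this follows from (11). So assume $u\le(\log L)^2$. Take
$$g(t)=e(t)/2\pi,\qquad\Lambda=1,\qquad v=u^{1/4},\qquad Z=\lceil vj_0\rceil.$$
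Then $Z\ll(\log L)^{3/2}$, $B+1\le L^2$ and $B/Z^2\ge L^{1/2}$. Proposition 7 bounds the sum in (1) by $O(N\Sigma/v+N/u)$.

For fixed $c\ge1$, Mertens' theorem gives
$$\sum_{m\in\mathcal M}\frac{c^{\omega(m)}}m\ll_c v^c,\tag{12}$$
where $\omega(m)\ge s(m)$ is the number of distinct prime factors. We split $\Sigma$ into three parts and use (8) in each.

*Classes with $s\le1$.* By (6) and the trivial bound for $\kappa$, they contribute
$$\ll1+\sum_{2^{j_0}<\ell\le2^Z}\frac1\ell\ll\log2v,$$
where $\ell$ runs over primes.

*Classes involving a short last block.* Every member of such a class is divisible by one of the $\lfloor L^2\rfloor$ largest primes of some $I_j$. By (12), they contribute
$$\ll v^2\sum_{j\ge j_0}L^22^{-j}\ll v^2/L\ll1.$$

*The remaining classes.* Here $2\le s\le Z$, and every block has at least $K=B/(sZ)\ge L^{1/2}$ elements. Lemma 6(ii) gives
$$\frac{\kappa(\mathcal C)}{|\mathcal C|}\ll L^{-1/8}+\frac{rsZ}{B\log L}\ll\frac{sv}u.$$
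Since $s2^s\ll3^s$, (12) shows that these classes contribute $O(v^4/u)=O(1)$.

Hence $\Sigma\ll\log2v$. The sum in (1) is $O(Nu^{-1/4}\log u)=O(Nu^{-1/5})$, which completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 3

Let $f$ be multiplicative with $|f|\le1$. By (2) in the real case and partial summation,
$$\sum_{d\le x}\frac{f(d)}d\psi\Big(\frac xd\Big)\ll1+L\log L\int_2^{x/2}\frac{dN}{N\log\min(N,x/N)}\ll L^2\log L.$$
Since $\sum_{k\le t}k=\frac12t^2-t\psi(t)+O(1)$, we obtain
$$\sum_{dk\le x}f(d)k=\frac{x^2}2\sum_{d=1}^\infty\frac{f(d)}{d^2}-x\sum_{d\le x}\frac{f(d)}d\psi\Big(\frac xd\Big)+O(x).$$
The left side is $\sum_{n\le x}\varphi(n)$ when $f=\mu$, and $\sum_{n\le x}\sigma(n)$ when $f=1$. ∎

## 7. Smooth numbers: proofs of Theorems 2 and 4

The heuristic in [BG, §3] supposes that a summand is constant on smooth numbers and cancels elsewhere. For our phases this can be arranged on average.

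Fix $A\ge1$ and put $y=\log X/\log\log X$. Let $D$ be the least common multiple of the $y$-smooth integers up to $(\log X)^A$. Then
$$\log D\le\pi(y)A\log\log X=o(\log X).$$
In the modular case we use the reciprocity formula
$$\frac{\bar n}q\equiv-\frac{q^*}n+\frac1{qn}\pmod1,\qquad qq^*\equiv1\pmod n.\tag{13}$$
Let $\rho$ denote Dickman's function.

**Proof of Theorem 2.** Sufficiency follows from (1). For necessity, pass to a subsequence on which $N\le(\log X)^A$ for a fixed $A$.

In the modular case $X=q$. Average over $a=Dh$ with $1\le h\le\sqrt q$.

* If $n\mid D$, then $e(a\bar n/q)=e(Dh/(qn))=1+o(1)$ uniformly.
* If $n\le N$ and $n\nmid D$, then (13) gives $\|D\bar n/q\|\ge1/(2n)$. The average of $e(a\bar n/q)$ is then $O(N/\sqrt q)=o(1)$.

An integer $n\le N$ divides $D$ exactly when it is $y$-smooth. By Dickman's theorem, some $a$ satisfies
$$\operatorname{Re}\sum_{n\le N}e(a\bar n/q)\ge(\rho(A)-o(1))N,$$
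and $\rho(A)>0$.

In the real case, average over the multiples $x$ of $D$ in $[X,2X]$. The average of $e(x/n)$ is $1$ if $n\mid D$, and $O(ND/X)$ otherwise. The same lower bound follows. ∎

**Proof of Theorem 4.** For $(a,q)=1$ and $1\le U<q$, put
$$V_U(a)=\sum_{n\le U}\frac{\psi(a\bar n/q)}n.$$
Lemmas 2.1 and 2.3 of [LS] give
$$\pi i\,\hat s_q(a)=V_{q-1}(a)+O(1),\qquad\sum_{a=1}^{q-1}|\pi i\,\hat s_q(a)-V_U(a)|^2\ll_\varepsilon qU^{-1+\varepsilon}.$$
The upper bound follows from the first formula, (2) and partial summation.

For the lower bound, take $U=\sqrt q$ and average over $a=-Dh$ with
$$1\le h\le H=\lfloor q/(2D)\rfloor=q^{1-o(1)}.$$
By the mean-square estimate, the averages of $\pi i\,\hat s_q(a)$ and $V_U(a)$ differ by $o(1)$.

Let $\psi^+$ agree with $\psi$ off the integers and equal $\frac12$ on them. Since $0<Dh/(qn)<1/n$, formula (13) gives
$$\psi(a\bar n/q)=\psi^+(Dhq^*/n)+O(1/n).$$
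The mean of $\psi^+(Dhq^*/n)$ over a full period in $h$ is $(n,D)/(2n)$. Hence the average of $V_U(a)$ is
$$\sum_{n\le U}\frac1n\Big(\frac{(n,D)}{2n}+O\Big(\frac1n+\frac nH\Big)\Big)\ge\frac12\sum_{n\mid D}\frac1n-O(1).$$
By Dickman's theorem and partial summation,
$$\sum_{n\mid D}\frac1n\ge\Big(\int_0^A\rho(t)\,dt-o(1)\Big)\log\log q.$$
Since $A$ is arbitrary and $\int_0^\infty\rho(t)\,dt=e^\gamma$, the lower bound follows. ∎
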